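\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{{\rm D}\hskip-0.65em/\,}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bP}{\bar\Psi}
\newcommand{\bp}{\bar\varphi}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\begin{document}
\title{Huygens' Principle for the Dirac Equation with a Gauge Field on a Curved Background}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
Abstract: We solve Hadamard's problem for the massless Dirac equation coupled to an arbitrary unitary gauge field on a smooth four-dimensional space-time. Huygens' principle forces the gauge field to vanish, and the metric to be locally conformal to a plane wave wherever its Weyl tensor is nonzero. No symmetry, field equation or Petrov type is assumed. An explicit example shows that the statement is false without unitarity.\\
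R\'esum\'e: Pour l'\'equation de Dirac sans masse coupl\'ee \`a un champ de jauge unitaire, le principe de Huygens impose que ce champ soit nul et que la m\'etrique soit localement conforme \`a une onde plane l\`a o\`u le tenseur de Weyl est non nul.
\end{quote}

Penrose's formula \cite{Pen} gives a massless field at a point $q$ of Minkowski space as an integral over the sphere in which the past cone of $q$ meets the data cone. Joudioux \cite{Jou} extended it to curved backgrounds by Friedlander's method \cite{Fri}, and noted that the construction applies to other bundles. The curved formula also contains an integral over all the data in the past of $q$. Its kernel is the \emph{tail} of the fundamental solution. The tail vanishes exactly when Huygens' principle holds, and deciding when this happens is Hadamard's problem \cite{Gun,BSW}.

Without a gauge field, W\"unsch \cite{W79} showed that the Weyl equation satisfies Huygens' principle on the plane waves
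$$2\,du\,dv+Q_{ij}(u)x^ix^j\,du^2-(dx^1)^2-(dx^2)^2 .$$
These are expected to be the only examples up to conformal rescaling. The published proofs cover conformally empty metrics and Petrov types N, D and III; see \cite{MS}. We shall use two of these results:
\begin{itemize}
\item[(N)] a type N space-time on which the Weyl equation satisfies Huygens' principle is locally conformal to a plane wave \cite{CM,AW,W94b};
\item[(III)] there is no such space-time of type III \cite[Theorem 1]{MS}.
\end{itemize}
A gauge field changes the nature of the problem. It produces a tail of its own, which can cancel the gravitational one at leading order. The Bach tensor then equals a multiple of the stress tensor, instead of vanishing. For scalar operators with a first order term the cancellation can be complete, as Czapor and McLenaghan found on a product of two surfaces \cite{CzM}. We show that this never happens for a Dirac field and a unitary connection.

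\begin{main}\label{T1}
Let $(M,g)$ be a smooth four-dimensional space-time and $E$ a Hermitian vector bundle with a unitary connection. If the massless Dirac equation twisted by $E$ satisfies Huygens' principle, then
\begin{enumerate}
\item the connection on $E$ is flat;
\item every point where the Weyl tensor is nonzero has a neighbourhood conformal to a plane wave.
\end{enumerate}
\end{main}
Thus, near each point of a dense open set, the operator is conformally equivalent to a sum of copies of the Dirac operator of a plane wave (flat space being the case $Q=0$). Conversely, these operators satisfy Huygens' principle by \cite{W79}.

\begin{main}\label{T2}
Let $M=AdS_2\times S^2$, with radii $2$ and $1$. The Dirac equation twisted locally by a non-unitary line bundle of curvature $\frac18{\rm vol}_{AdS_2}+\frac i4{\rm vol}_{S^2}$ satisfies Huygens' principle.
\end{main}

We use G\"unther's method of moments \cite{Gun}, applied to the Weyl equation in \cite{W94a} and to gauge fields in \cite{Sch}. The third moment contains the Eastwood--Dighton tensor, whose role in characterizing conformally Einstein metrics is due to \cite{KNT,BM}. We show that in the presence of a field it produces a complex vector field $K$. In the generic case the fourth moment then equates two Hermitian forms of incompatible signatures. A mixed invariant of the kind appearing in \eqref{3o} occurs in conformal higher spin theory \cite{BT}.

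The first part introduces the moments and proves Theorem \ref{T2}. The second computes the first four moments. The third proves Theorem \ref{T1} for line bundles, and the fourth treats arbitrary rank.

\tableofcontents

\medskip
\noindent\textbf{Notations and conventions.} All considerations are local. Spinor and spin coefficient conventions are those of \cite{PR}.
\begin{enumerate}
\item $\Psi,\Phi,\Lambda$ are the curvature spinors and $P_{ab}=\Phi_{ab}-\Lambda g_{ab}$. The curvature of $E$ is $iF$, with $F_{ab}=\vp_{AB}\epsilon_{A'B'}+\vp^*_{A'B'}\epsilon_{AB}$. In rank one we write $\bp$ for $\vp^*$.
\item We put $\Psi(\chi)_{AB}=\Psi_{AB}{}^{CD}\chi_{CD}$ and $(\vp\times\chi)_{AB}=\vp_{(A}{}^C\chi_{B)C}$. The determinant of $\chi\mapsto\Psi(\chi)$ is $J$. Further,
$$Y_{ABCA'}=\nabla_{A'(A}\vp_{BC)},\qquad Z_{ABCA'}=\nabla_{DA'}\Psi_{ABC}{}^D,\qquad C_{ABCD}=\nabla_{A'(A}Z_{BCD)}{}^{A'},$$
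and $B_{ABA'B'}=\nabla_{CA'}Z_{AB}{}^C{}_{B'}+\Psi(\Phi)_{ABA'B'}$ is the Bach spinor.
\item \emph{Unwritten indices are contracted with an auxiliary spinor $\xi$ or with $\bar\xi$}, after differentiation. Thus $\Psi$ is a quartic in $\xi$ and $\Psi^A$ a cubic. We put $\ell=\xi\bar\xi$, $D=\nabla_\ell$ and $\Psi\cdot\pi=\Psi^A\pi_A$.
\item Numerical subscripts are components in a spin frame $(o,\iota)$ with tetrad $(l,n,m,\bar m)$. We then take $\xi=o+y\iota$, and call the coefficient of $y^j\bar y^k$ the $(j,k)$ coefficient.
\item $\beta=\sqrt{5/3}$.
\end{enumerate}

\section{Geometric and analytic preliminaries}

\subsection{The tail and its moments}

On a small causal domain, $\D^2$ has a retarded fundamental solution $\tilde U\delta^+(\Gamma)+\tilde VH^+(\Gamma)$ \cite{Fri}. The tail is $T(x,x')=\D_x\tilde V(x,x')$. It solves the Dirac equation in $x$ and the transposed equation in $x'$. Huygens' principle is equivalent to $T=0$ \cite{Gun,W79}.

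The Dirac equation consists of the Weyl equation $\nabla^{AA'}\phi_A=0$ twisted by $E$, and the conjugate of the Weyl equation twisted by $\bar E$. So the Weyl tail $T_{AA'}$ must vanish both for $\vp$ and for $-\vp^T$.

Let $\gamma$ be the null geodesic through $p$ with tangent $\ell$. Using parallel transport along $\gamma$, define the moments at $p$ by
$$T_{AA'}\big(\gamma(s/2),\gamma(-s/2)\big)\xi^A\bar\xi^{A'}\sim\sum_{r\ge1}s^{r-1}M_r .$$
They have the following properties.
\begin{enumerate}
\item[(a)] By Hadamard's transport equations, $M_r$ is a universal equivariant polynomial of spinor type $(r,r)$ and weight $r+2$. Here curvatures have weight $2$ and $\nabla$ has weight $1$. Up to a common factor its coefficients are real when it is written in terms of $i\vp$ and $i\vp^*$, because the same equations are real in split signature.
\item[(b)] Under $\hat g=\Omega^2g$, the left side above is multiplied by $\Omega^{-2}$ at each end, and $d\hat s=\Omega^2ds$. Put $\Upsilon=d\log\Omega$. If $\Omega(p)=1$ and $M_1\equiv0$, then $M_2$ and $M_3$ are unchanged at $p$. The change in $M_4$ is a combination of $M_2D\Upsilon$, $M_2\Upsilon^2$ and $\Upsilon DM_2$.
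\item[(c)] If $M_1\equiv M_2\equiv0$, then $M_3$ is divergence free. Indeed, the Weyl equations in the two variables make the first nonvanishing Taylor coefficient of $T$ totally symmetric, so this coefficient is $M_3$. The sum of their traces is $(\nabla_x+\nabla_{x'})^{AA'}T_{AA'}=0$, and its leading term is the claim.
\end{enumerate}

\subsection{Test backgrounds}

Take $g=2\,du\,dv+2Vdu^2-2\,dz\,d\bar z$ and the connection $d+ia\,du$. Here $V=O(|z|^2)$ and $a=O(|z|)$ do not depend on $v$. On the axis $z=v=0$, with $\ell=\partial_u$ and $m=\partial_z$,
$$\Psi=V_{zz},\quad \Phi=V_{z\bar z},\quad Z=-V_{zz\bar z},\quad C=V_{zzz\bar z},\quad B=V_{zz\bar z\bar z},\quad \vp=-a_z .$$
The Weyl equation reads $\partial_v\phi_0=\partial_z\phi_1$ and $(\partial_u-V\partial_v+ia)\phi_1=\partial_{\bar z}\phi_0$. The $00'$ component of its fundamental solution is therefore $\partial_v^{-1}\partial_z\partial_{\bar z'}$ applied to the scalar one, up to a constant.

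Replacing $\partial_v$ by $1/\hbar$ turns Hadamard's series into the WKB series of the kernel of
$$\partial_u-\hbar\partial_z\partial_{\bar z}-V/\hbar+ia .$$
The term $H^+(\Gamma)$ corresponds to the first correction in $\hbar$. Expand this kernel in $V$ and $a$. Up to a universal nonzero factor, which we absorb in $T$, the tail between $u=0$ and $u=1$ is the coefficient of $\hbar$ in
\begin{equation}\label{wick}
\Big(1+\hbar\,\partial_{z_1}\partial_{\bar z_0}\Big)\Big\langle {\rm T}\exp\int_0^1\big(V/\hbar-ia\big)(t,z(t))\,dt\Big\rangle\Big|_{z_0=z_1=0}.
\end{equation}
Here $z(t)=tz_1+(1-t)z_0+b(t)$, and the bracket is evaluated by Wick's rule with
$$\langle b(t)\bar b(t')\rangle=\hbar G,\qquad G=\min(t,t')\big(1-\max(t,t')\big).$$
Each order in $V$ and $a$ is a finite sum of elementary integrals.

\subsection{Proof of Theorem \ref{T2}}

Everything is analytic. We may therefore compute on a product of Riemannian surfaces, of curvatures $K_1=1$ and $K_2=-\frac14$, and then complexify. The surfaces carry the fields $q_jK_j{\rm vol}$, with $q_1=\frac14$ and $q_2=\frac12$.

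The spinor bundle splits into four lines $(\pm\pm)$, of charges $q_j\pm\frac12$. On each line,
$$\D^2=L_1+L_2-K_1q_1^2-K_2q_2^2=L_1+L_2,$$
where $L=\nabla^*\nabla+K(\frac14+q^2)$ for the charge $q$. When $K=1$, the radial part of $-L$ is conjugate to $\partial_r^2+\frac14\sin^{-2}r-q^2\cos^{-2}\frac r2$. The ratio of its first two Hadamard coefficients is therefore
$$\frac1{4r^2}-\frac{\cot r}{4r}-\frac{2q^2\tan(r/2)}{r}.$$
The line $(--)$ has charges $-\frac14$ and $0$. The ratios for its two factors are
$$\frac1{4r_1^2}-\frac{\cot(r_1/2)}{8r_1}\qquad\text{and}\qquad\frac1{4r_2^2}-\frac{\coth(r_2/2)}{8r_2}.$$
Their sum vanishes on the cone $r_2=ir_1$. So the entry $\tilde V_{--}$ vanishes on the cone, and hence identically, by uniqueness for the characteristic problem.

Since $\D$ commutes with the Green operator of $\D^2$, both the column and the row $(--)$ of $T$ vanish. Each remaining entry joins $(++)$ to $(+-)$ or to $(-+)$. It is a bounded radial function $d$ times an angular factor $e^{\pm i\theta_j}$. The Dirac equation in $x$ or in $x'$ reduces to $(\partial_{r_j}+1/r_j+O(1))d=0$, so $d=0$. \qed

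\section{Derivation of the necessary conditions}

\begin{proposition}\label{cond}
Huygens' principle implies
\begin{equation}\label{12}
\nabla^{AA'}\vp_{AB}=0,\qquad 3\vp\vp^*+\vp^*\vp=\tfrac35B .
\end{equation}
In rank one the second equation is $B=4\beta^2|\vp|^2$, and moreover
\begin{gather}
\Im\big(\bP^{A'}Z_{A'}+5\bp Y\big)=0,\label{3e}\\
\Re\big(\bP^{A'}Y_{A'}+3\bp Z\big)=0,\label{3o}\\
\Im\big(-\bP^{A'}DY_{A'}+Y_{A'}D\bP^{A'}+3\vp D\bar Z-5Y\bar Z+6\vp\bP^{A'}\Phi_{A'}-2\bP\Psi^A\vp_A\big)=0,\label{4o}
\end{gather}
\begin{multline}\label{4e}
-8\nabla_a\Psi\nabla^a\bP+102|Z|^2+\Re\big(64C\bP+38\bP^{A'}DZ_{A'}+26Z_{A'}D\bP^{A'}\big)\\
+38\Psi^A\bP^{A'}\Phi_{AA'}+90\Lambda|\Psi|^2+88|Y|^2-66\Re(\bp DY)+198\Phi|\vp|^2-252\Re(\vp^2\bP)=0 .
\end{multline}
\end{proposition}

For $\vp=0$, equation \eqref{4e} agrees with the known condition V for the Weyl equation \cite{MS}.

\begin{proof}
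\emph{Step 1: the possible terms.} Call a scale \emph{normal} at $p$ if $P_{ab}$ and its symmetrized derivatives up to order four vanish at $p$. Any scale can be made normal with $\Omega(p)=1$ and $\Upsilon(p)=0$. In a normal scale all curvature derivatives that occur are expressed through those of $\Psi$ and $\bP$.

By weight and type, $M_1$ is a multiple of the Yang--Mills current. Formula \eqref{wick} with $a=|z|^2$ gives $-i/3$, so the multiple is nonzero. We assume from now on that the current vanishes.

The Clebsch--Gordan rule and the Ricci identities then leave the following monomials and their conjugates. In higher rank the factors may come in any order.
\begin{itemize}
\item $M_2$: \ $B$, $\vp\bp$.
\item $M_3$: \ $DB$, $\bP^{A'}Z_{A'}$, $\bp Y$, $\bP^{A'}Y_{A'}$, $\bp Z$.
\item $M_4$: \ $D^2B$, the monomials of \eqref{4o} and \eqref{4e} free of $\Phi$ and $\Lambda$, and $\bP\Psi^{AB}\Psi_{AB}$.
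\end{itemize}
In rank one, the parts of $M_r$ that are even and odd in $\vp$ vanish separately. We use $\Im M_3$ and $\Re M_4$. By (a), they are real combinations of the real or imaginary parts displayed.

\emph{Step 2: the tests.} Put $\lambda=t(1-t)$. In the table, conjugate terms are added where needed to make $V$ and $a$ real. The last column gives the indicated term of the coefficient of $\hbar$ in \eqref{wick}.
$$
\begin{array}{c|c|l}
V&a&\\ \hline
\varepsilon(t)|z|^4&0&6\int\lambda^2\varepsilon\\[2pt]
0&f(t)z&-\iint_{t>t'}\big[(G+t(1-t'))f(t)f^*(t')+2Gf^*(t)f(t')\big]\\[2pt]
\kappa z^3&0&\frac2{35}|\kappa|^2\\[2pt]
\kappa z^2\bar z&0&\frac{11}{126}|\kappa|^2\\[2pt]
\frac12\psi z^2+\varepsilon z^3\bar z&0&\frac8{105}\Re(\psi\bar\varepsilon)\\[2pt]
\frac12\psi z^2&fz&-\frac1{20}\Re(\psi\bar f^2)\\[2pt]
\frac12\psi(t)z^2&\frac12f(t)z^2&-i\iint\big(\frac12G^2+Gt(1-t')\big)\big(f(t)\bar\psi(t')+\psi(t)\bar f(t')\big)\\[2pt]
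\kappa(t)z^2\bar z&f(t)z&-i\iint\lambda(t)\big[(4G+2t(1-t'))\kappa(t)\bar f(t')+(4G+2t'(1-t))\bar\kappa(t)f(t')\big]
\end{array}
$$
The needed values include
$$\iint G^2=\tfrac1{90},\quad\iint G^3=\tfrac1{560},\quad\iint Gt(1-t')=\tfrac7{360},\quad\iint Gt(1-t')(t-t')=\tfrac1{360},$$
$$\iint G^2t(1-t')=\tfrac{13}{5040},\qquad\iint\lambda(t)\lambda(t')G=\tfrac{17}{5040}.$$

For one more test, add to $V=\Re(\psi z^2)$ a constant magnetic field along the axis, $\vp_1=-ib/2$. To first order in $b$, the Larmor rotation removes it and replaces $(\psi,\bar\psi)$ by $(\psi e^{\hbar bt},\bar\psi e^{-\hbar bt})$. This contributes $b|\psi|^2\iint Gt(1-t')(t-t')=b|\psi|^2/360$.

In all these tests $P=0$ on the axis. The normalizing factor is then $1+O(|x|^3)$, and it changes neither the moments nor the monomials. Expanding at $t=\frac12$ gives
\begin{align*}
M_2&=\tfrac1{20}B-\tfrac1{12}(3\vp\vp^*+\vp^*\vp),\\
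\Im M_3&=-\tfrac1{60}\Im\big(x_0\bP^{A'}Z_{A'}+5\bp Y\big)-\tfrac1{20}\Re\big(\bP^{A'}Y_{A'}+3\bp Z\big).
\end{align*}
The odd part of $\Re M_4$ is $-\frac1{360}$ times \eqref{4o} with $\Phi=0$. Its even part is
\begin{multline*}
\tfrac1{1120}D^2B+\tfrac1{180}|Y|^2-\tfrac1{40}\Re(\bp DY)+\tfrac1{5040}\Big[-8\nabla_a\Psi\nabla^a\bP+102|Z|^2\\
+\Re\big(64C\bP-252\vp^2\bP+2x_1\bP^{A'}DZ_{A'}+2x_2Z_{A'}D\bP^{A'}+x_3\bP\Psi^{AB}\Psi_{AB}\big)\Big].
\end{multline*}
Four real constants $x_0,\dots,x_3$ remain to be found.

\emph{Step 3: $x_0=1$.} Write $({\rm div}X)_{ABA'B'}=\nabla_{CA'}X_{AB}{}^C{}_{B'}$. The definition of $B$, Maxwell's equation and the Ricci identities give
\begin{equation}\label{div}
{\rm div}Z=B-\Psi(\Phi),\qquad{\rm div}Y=2\vp\times\Phi+\epsilon_{A'B'}\big(\Psi(\vp)-4\Lambda\vp\big).
\end{equation}
Equations \eqref{12} have Taylor series solutions with arbitrary $\Psi(p),\vp(p)$ and with $Y=Z=P=0$ at $p$. Indeed they only fix higher derivatives, and they are compatible because $B$ and $|\vp|^2$ are both divergence free. At such a point, \eqref{div} shows that $\bP^{A'}Z_{A'}$ has divergence $\frac{20}3\vp\overline{\Psi(\vp)}$ and that $\bp Y$ has divergence $\frac43\bp\Psi(\vp)$. Property (c) gives $x_0=1$.

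\emph{Step 4: $x_1=19$, $x_2=13$.} The first order conformal variations, when $\nabla\Upsilon(p)=0$, are
\begin{gather*}
\delta Z_{A'}=\Psi^A\Upsilon_{AA'},\qquad\delta Y_{A'}=-3\vp\Upsilon_{A'},\qquad\delta\nabla_{AA'}\Psi=-4\Upsilon_{A'}\Psi_A,\\
\delta D\Psi_A=-3\Upsilon\Psi_A-\Upsilon_A\Psi,\qquad\delta\nabla_{B'}Z_{A'}=\Upsilon_{AA'}\nabla_{B'}\Psi^A-4\Upsilon_{B'}Z_{A'}-\Upsilon_{A'}Z_{B'} .
\end{gather*}
Take $\vp=0$. By (b), the variation of the square bracket vanishes, since $DB$ is independent of $\Psi$ and $\nabla\Psi$. At $\xi=o$, the coefficients of $\Upsilon_{00'}\bP_0(\nabla_n\Psi)_0$ and of $\Upsilon_{00'}\bP_1(\nabla_l\Psi)_1$ give
$$4x_1+4x_2=128,\qquad4x_1+2x_2=102 .$$

\emph{Step 5: arbitrary scales.} Substituting $B=\frac{20}3|\vp|^2$ gives \eqref{4o} and \eqref{4e} in a normal scale, up to the term in $x_3$. Under a rescaling with $\Omega(p)=1$ and $\Upsilon(p)=0$,
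$$\delta P=-\nabla\Upsilon,\qquad\delta DY_{A'}=3\vp\,\delta\Phi_{A'},\qquad\delta DZ_{A'}=-\Psi^A\ell^b\delta P_{bAA'},\qquad\delta C=-2\Psi\,\delta\Lambda .$$
The terms in $\Phi$ and $\Lambda$ in \eqref{4o} and \eqref{4e} cancel these variations. So the equations hold in every scale.

\emph{Step 6: $x_3=0$.} Consider a product of two surfaces of constant curvature, with parallel $F$. Then $Y=Z=0$, $\Psi_2=-2\Lambda$, and \eqref{12} gives $-2\Psi_2\Phi_{11}=\frac{20}3|\vp_1|^2$. The left side of \eqref{4e}, multiplied by $-\Psi_2/12$, is $|y|^4$ times
\begin{equation}\label{prod}
135\Psi_2^4+504\Psi_2^2\Re\vp_1^2+880|\vp_1|^4 .
\end{equation}
The term in $x_3$ adds a nonzero multiple of $x_3\Psi_2^4$. All these identities are polynomial, so they also apply to complex $F$, with $\vp$ and $\bp$ independent. In the example of Theorem \ref{T2}, all moments vanish for both chiralities and, by reflection, for both signs of $F$. There
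$$\Psi_2^2=\tfrac1{64},\qquad\vp_1\bp_1=\tfrac3{256},\qquad\tfrac12(\vp_1^2+\bp_1^2)=-\tfrac5{256},$$
and \eqref{prod} is zero. Hence $x_3=0$.
\end{proof}

\section{Solution of the problem for an electromagnetic field}

In this section $E$ has rank one, and \eqref{12}--\eqref{4e} hold on an open set. They then hold in every conformal scale, and also with $\vp$ replaced by $-\vp$. Each proof is by contradiction, so we shrink the open set freely to make ranks and algebraic types constant and distinguished spinors smooth.

\subsection{Reduction of the third and fourth moments}

Put $U_\pm=Z\pm\beta Y$ and $u_\pm^A=\Psi^A\mp3\beta\vp\,\xi^A$. The maps $A_\pm\pi=u_\pm^A\pi_A$ send spinors to cubics. In components,
\begin{equation}\label{rows}
(A_\pm\pi)_j=\big(\Psi_{j+1}\mp(3-j)\beta\vp_j\big)\pi_0-\big(\Psi_j\pm j\beta\vp_{j-1}\big)\pi_1 .
\end{equation}
Since $3\beta^2=5$, equations \eqref{3e} and \eqref{3o} combine into
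\begin{equation}\label{fact}
\bar u_-^{A'}U_{+A'}=u_+^A\bar U_{-A}.
\end{equation}
If $A_-$ is injective, it follows that $U_{+A'}=u_+^AK_{AA'}$ for some complex one-form $K=k+iw$. If $A_+$ is injective as well, $K$ is unique and $U_{-A'}=u_-^A\bar K_{AA'}$. In that case
\begin{equation}\label{ZY}
Z_{A'}=\Psi^Ak_{AA'}-3i\beta\vp\,w_{A'},\qquad Y_{A'}=-3\vp\,k_{A'}+\tfrac i\beta\Psi^Aw_{AA'} .
\end{equation}
A rescaling adds $\Upsilon$ to $K$. With $\cF_{ab}=\vp_{AB}\epsilon_{A'B'}-\bp_{A'B'}\epsilon_{AB}$, we can therefore define the conformally invariant tensor
$$\cP_{ab}=P_{ab}+\nabla_aK_b+K_aK_b-\tfrac12K_cK^cg_{ab}-\beta\cF_{ab}.$$

Let $\cL(\eta\otimes\pi)$ be the contraction of the cubic $A_+\pi$ with $\eta$. Explicitly, $\cL(n)=\Psi(n)-2\beta(\vp\times n+n_C{}^C\vp)$, where only the symmetric part of $n_{CD}$ enters the first two terms.

\begin{lemma}\label{LP}
If $U_+=A_+K$, then $\cL(\cP)=0$, where $\cL$ acts on the unprimed indices. Equivalently, $\cP_{DD'EE'}u_+^E$ is totally symmetric in its four unprimed indices.
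\end{lemma}
\begin{proof}
For any spinor field $\pi$, Maxwell's equation gives
\begin{equation}\label{leib}
\nabla_{CA'}(A_+\pi)_{AB}{}^C=\cL(\nabla_{A'}\pi)_{AB}+U_{+AB}{}^D{}_{A'}\pi_D .
\end{equation}
Apply this to $K$. The last term becomes $\cL$ applied to $K_{CB'}K_{DA'}$, which is $K_aK_b-\frac12K_cK^cg_{ab}$. The left side is ${\rm div}\,U_+$, given by \eqref{div}. Collecting terms, $\cL(\cP)=B-4\beta^2\vp\bp=0$.
\end{proof}

\begin{lemma}\label{alt}
Suppose that $A_+$ and $A_-$ are injective.
\begin{enumerate}
\item At a point where $\cP\ne0$, one of the following holds:
\begin{itemize}
\item both images are the space of multiples of $\vp$;
\item there is a spinor $e$ such that both images contain $e^3$ and $\cP_{ab}=e_A\bar e_{A'}v_b$.
\end{itemize}
\item If $\cP=0$ and the scale is chosen with $k=0$ at a point, then at that point
\begin{equation}\label{sig}
X_a\bar X^a=\tfrac{128}5\big(|p|^2+9w^2|\vp|^2\big)+16w_aw^a|\Psi|^2-96\Re(\vp^2\bP).
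\end{equation}
Here $w=w_a\ell^a$, $p=\Psi^Aw_A$ and $X_a=\nabla_a\Psi+\frac{4i}\beta R_a$, where
$$R^{AA'}=\vp\,\xi^A\big(w_{0'}\bar\iota^{A'}-w_{1'}\bar o^{A'}\big)$$
is a quartic in $\xi$, independent of the frame.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the scale so that $k=0$ and $P_{ab}=w_aw_b-\frac12w_cw^cg_{ab}$ at the point. Then
\begin{equation}\label{dK}
\nabla_ak_b=\Re\cP_{ab},\qquad\nabla_aw_b=-i\beta\cF_{ab}+\Im\cP_{ab}.
\end{equation}
Differentiate \eqref{ZY} and put $q=w_AD\Psi^A$. Omitting the terms in $\cP$, we find
\begin{gather*}
DZ=3wp,\qquad DY=\tfrac i\beta q+\bp\Psi,\qquad C=\tfrac32w_aw^a\Psi-10\vp^2,\\
\bP^{A'}DZ_{A'}=3|p|^2+5\vp^2\bP,\qquad Z_{A'}D\bP^{A'}=-3i\beta\vp\bar q,\\
\Psi^A\bP^{A'}\Phi_{AA'}=|p|^2+\tfrac14w_aw^a|\Psi|^2,\\
\Im\big(-\bP^{A'}DY_{A'}+Y_{A'}D\bP^{A'}\big)=2\Im(\bP\Psi^A\vp_A).
\end{gather*}

In \eqref{4o} these terms cancel. The terms in $\cP$ add up to $-\beta^{-1}\Im\cN$, where
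$$\cN=\ell^a\cP_{aEE'}u_+^E\bar u_-^{E'}.$$
So $\cN$ is a Hermitian form of type $(4,4)$. Lemma \ref{LP}, applied to $\vp$ and to $-\vp$, shows that $\cN_{DD'}=\cP_{DD'EE'}u_+^E\bar u_-^{E'}$. By injectivity, $\cN\ne0$ when $\cP\ne0$.

Every quartic in the range of $\cN$ thus has its partial derivatives in the images of both $A_+$ and $A_-$. If one such quartic is not a fourth power, the two images coincide, and so they contain the image of $A_+-A_-$. This is the first alternative. Otherwise the range is spanned by one fourth power $e^4$, which gives the second.

If $\cP=0$, equation \eqref{4e} becomes
$$-8\nabla_a\Psi\nabla^a\bP+\tfrac{64}\beta\Re(iq\bp)+\tfrac{1024}5|p|^2+1728w^2|\vp|^2+128w_aw^a|\Psi|^2-768\Re(\vp^2\bP)=0 .$$
We have $q\bp=\bar R^a\nabla_a\Psi-3i\beta w^2|\vp|^2$ and $R_a\bar R^a=-w^2|\vp|^2$. Completing the square gives \eqref{sig}.
\end{proof}

\subsection{The case of a vanishing field}

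\begin{proposition}\label{vac}
If $\vp=0$, then $\Psi$ is everywhere of type III, N or O.
\end{proposition}
\begin{proof}
Otherwise $A_+=A_-$ is injective on an open set, and $K$ is real.

Suppose $J=0$, as in Brans' theorem on vacuum fields \cite{Bra}. In some frame, $\Psi_1=\Psi_2=\Psi_3=0$ and $\Psi_0\Psi_4\neq0$. By \eqref{ZY}, $Z_{2A'}=\Psi_4(\kappa,\sigma)$ vanishes. Sachs' equation then gives $\Psi_0=0$, a contradiction.

Suppose $J\ne0$. By Lemma \ref{LP}, $\cP$ is pure trace. So $K$ is closed, and the scale with $K=0$ is Einstein (this is the argument of \cite{KNT}). In that scale $Z=0$, and \eqref{4e} reads
$$\nabla_a\Psi\nabla^a\bP=\tfrac{45}4\Lambda|\Psi|^2 .$$
If $\nabla\Psi\equiv0$, then $\Lambda=0$. The curvature operator $\mathcal R$ on symmetric spinors is then invertible. Its image annihilates $\Psi$ by the Ricci identity, which is absurd. So we may assume $\nabla\Psi\ne0$.

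The Hermitian form $g(v,\bar v)$ has signature $(1,3)$, so its isotropic subspaces have dimension at most one. Applying this to the functionals on quartics that annihilate $\Psi$, we get
$$\nabla_a\Psi=v_aX+v'_a\Psi,\qquad g(v,\bar v)=0,$$
with $X$ independent of $\Psi$. The equation $Z=0$ excludes $v=0$. It also excludes $g(v,v)\neq0$: in that case $X_{ABCD}=\Psi_{ABC}{}^En_{DE}$, and symmetry forces $\Psi(n)=0$, hence $X\propto\Psi$.

So $v$ is null and $g(v,\bar v)=0$, and we may take $v=l$. Contracting $Z=0$ with $\bar o$ gives $v'_{AA'}\bar o^{A'}=0$. Therefore
$$\nabla_l\Psi=\nabla_{\bar m}\Psi=0,\qquad\nabla_m\Psi=c\Psi,\qquad-|c|^2=\tfrac{45}4\Lambda .$$
The curvature $R(l,\bar m)$ acts trivially on unprimed spinors. Hence $[l,\bar m]\perp l$, and by conjugation $[l,m]\perp l$. It follows that $\chi=\mathcal R(oo)$, which represents $R(l,m)$, preserves the line of $\Psi$. As $J\ne0$, it annihilates $\Psi$.

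View $\chi$ and $oo$ as elements of $\mathfrak{sl}_2$. Then $\mathcal R[\chi,oo]=[\chi,\chi]=0$. If $\mathcal R$ were invertible, $\chi$ would be a nonzero multiple of $oo$ and $\Psi$ would be of type N. So $\det\mathcal R\equiv0$.

Now $\mathcal R$ is $\Psi$ plus a multiple of $\Lambda$, so $\Lambda\ne0$ and $c\ne0$. On polynomial invariants of $\Psi$, the operator $c^{-1}\nabla_m$ is the Euler operator. Every homogeneous part of $\det\mathcal R$ must therefore vanish, in particular $J$. This is a contradiction.
\end{proof}

From now on $\vp\neq0$. We call $(\vp,\Psi)$ \emph{aligned} if $\vp_0=\Psi_0=\Psi_1=0$ in some frame.

\subsection{Shear-free congruences}

Suppose $\kappa=\sigma=0$. Choose the scale so that $\rho=i\omega$ is imaginary, and take the frame parallel along $l$. Sachs' equations give $\nabla_l\omega=0$, $\Phi_{00}=\omega^2$ and $\Psi_0=0$.

Let $\nu\le2$ be the lowest order in $y$ of the pair $(\vp,\Psi_A\iota^A)$, and write
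$$\vp=fy^\nu+\cdots,\qquad\Psi_A\iota^A=hy^\nu+\cdots,\qquad Z=zy^\nu+\cdots .$$
On these leading coefficients $D$ acts as $\cD=\nabla_l+i\nu\omega$. Also $\nabla_a\Psi=4hy^\nu o^A\nabla_ao_A+O(y^{\nu+1})$ and $z=\cD h-4i\omega h$. The $(\nu,\nu)$ coefficient of \eqref{4e} is thus
\begin{multline}\label{tw}
166\omega^2|h|^2+102|z|^2+\Re\big(38\bar h\,\cD z+26z\,\overline{\cD h}\big)\\+88|\cD f|^2-66\Re(\bar f\cD^2f)+198\omega^2|f|^2=0 .
\end{multline}

\begin{lemma}\label{ker}
Unless $\vp$ is null and $(\vp,\Psi)$ is aligned, the kernels of $A_\pm$ are spanned by roots of $\vp$. If a kernel is spanned by a root of $\vp$, then $(\vp,\Psi)$ is aligned.
\end{lemma}
\begin{proof}
Changing the sign of $\vp$ if necessary, let $A_+o=0$. By \eqref{rows}, $\Psi_j=-j\beta\vp_{j-1}$ for $j\le3$. This proves the second statement.

Assume $\vp_0\neq0$. If $A_-$ had a kernel, it would differ from $o$, and taking it to be $\iota$ in \eqref{rows} would give $\vp_0=0$. So $A_-$ is injective, and $U_+=A_+K$.

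The cubic $\theta=A_+\iota$ has $\theta_j=4\beta\vp_j$ for $j\le2$. If it is a cube $e^3$, then $\vp\propto e^2$ and $\Psi\propto oe^3$, which is the excluded case. So it is not a cube, and $\ker\cL=\{\eta\otimes o\}$. Applying \eqref{leib} to $\pi=o$ now gives
$$\kappa=\sigma=0,\qquad K_{0A'}=-(\rho,\tau).$$

We can use \eqref{tw} with $\nu=0$ and $h=-\beta f$. At $\xi=o$, equations \eqref{3e} and \eqref{3o} give $\cD f=i\omega f$, so that $z=-3i\omega h$. Then \eqref{tw} reads $(1120\beta^2+352)\omega^2|f|^2=0$. Hence $\rho=0$.

The Newman--Penrose equation for $\delta\rho$ gives $\Phi_{01}=\Psi_1=-\beta\vp_0$. Since $K_{00'}=0$ and $\nabla_{\bar m}l\propto l$,
$$\cP(\bar m,l)=\Phi_{10}-\beta\bp_0=-2\beta\bp_0\neq0 .$$
But Lemma \ref{LP} and the description of $\ker\cL$ give $\cP_{a0B'}=0$.
\end{proof}

\subsection{The non-aligned case}

\begin{proposition}
There is no open set on which $(\vp,\Psi)$ is nowhere aligned.
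\end{proposition}
\begin{proof}
On such a set, $A_\pm$ are injective by Lemma \ref{ker}. We first make a remark. Suppose that on an open set $w$ is a multiple, possibly zero, of $L=e\bar e$, and that $\cP_{ab}=L_av_b$, possibly with $v=0$. Contract the second equation of \eqref{dK} with $L^b$ and with any vector orthogonal to $L$. This gives
\begin{equation}\label{root}
\vp(e)=0 .
\end{equation}

\emph{Case $\cP=0$.} Regard \eqref{sig} as an equality of Hermitian forms on the space $W$ of functionals on quartics that annihilate $\Psi$. We have $\dim W\geq4$. The left side has at most one positive direction, since $g$ has signature $(1,3)$.

If $w_aw^a\ne0$, write $w_a=\varepsilon_1e_1\bar e_1+\varepsilon_2e_2\bar e_2$ with $\varepsilon_j=\pm1$. On $W$ we have $|p|^2=w\,\Psi^A\bP^{A'}w_{AA'}$ and $e_1(\Psi\cdot e_2)=e_2(\Psi\cdot e_1)$. So the right side of \eqref{sig} is $\frac{128}5$ times
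$$\sum_{j=1}^2\big(|e_j(\Psi\cdot e_j)|^2+9|e_j^2\vp|^2\big)+2\varepsilon_1\varepsilon_2\big(|e_1(\Psi\cdot e_2)|^2+9|e_1e_2\vp|^2\big).$$
The cubics $\Psi\cdot\pi$ and $\vp\pi$ have no common root, by non-alignment. In particular they span a space of dimension at least three, and so their products with linear forms span all quartics. The six quartics above therefore embed $W$ in $\mathbb C^6$, on which the form has at least four positive directions. It then has at least two on $W$, a contradiction.

If $w_aw^a=0$ on an open set, \eqref{root} shows that $w$ does not vanish identically, and that $w=\pm o\bar o$ with $\vp_0=0$. The right side of \eqref{sig} is then a positive multiple of $|y\,\Psi\cdot o|^2+9|y^2\vp|^2$. Since $(\Psi_0,\Psi_1)\neq0$, the quartics $\Psi$, $y\,\Psi\cdot o$ and $y^2\vp$ have distinct orders at $y=0$. Again there are two positive directions.

\emph{Case $\cP\neq0$.} The first alternative of Lemma \ref{alt} would make a root of $\vp$ a double root of $\Psi$. So the second holds, and $A_\pm\pi_\pm=e^3$ for some spinors $\pi_\pm$.

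If $\pi_+\propto\pi_-$, then $\vp\pi_+\propto e^3$ and the pair is aligned. So $\pi_+$ and $\pi_-$ are independent. If $\vp(e)=0$, both cubics $\Psi\cdot\pi_\pm$ vanish at $e$, and the pair is again aligned. So $\vp(e)\ne0$.

The identity $(\Psi\cdot\pi_+)\cdot\pi_-=(\Psi\cdot\pi_-)\cdot\pi_+$ shows that $\vp\times(\pi_+\pi_-)$ is a multiple of $e^2$. It is apolar to $\vp$, while $e^2$ is not, so it vanishes. Thus $\vp\propto\pi_+\pi_-$.

Take $o\propto\pi_+$ and $\iota\propto\pi_-$, normalized so that $e_0=e_1$. By \eqref{rows},
$$\Psi=\Psi^\circ+\mu e^4,\qquad\mu\ne0,$$
where $\Psi^\circ$ has the single component $\Psi_2^\circ=-2\beta\vp_1$. The contribution of $\Psi^\circ$ to $Z$ has components $\beta(-3Y_0,Y_1,-Y_2,3Y_3)$.

Insert \eqref{ZY} here, with $k=0$ at the point. The part of $Y$ coming from $\Psi^\circ$ reproduces $Z=-3i\beta\vp w$ exactly. The remaining part gives a nonzero multiple of $e^Aw_{AA'}$ times the cubic with components $(-3,1,-1,3)$. This cubic does not vanish at the root $y=-1$ of $e$, whereas the contribution of $\mu e^4$ to $Z$ does. Hence $e^Aw_{AA'}=0$, that is, $w\propto e\bar e$. Now \eqref{root} contradicts $\vp(e)\neq0$.
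\end{proof}

\subsection{The aligned case}

Assume $\vp_0=\Psi_0=\Psi_1=0$.

\begin{lemma}\label{kundt}
In a suitable scale, $\kappa=\sigma=\rho=0$. In a frame parallel along $l$, the components $\vp_\nu$ and $\Psi_{\nu+1}$ are constant along $l$.
\end{lemma}
\begin{proof}
If $\vp$ is null, $\kappa=\sigma=0$ by Maxwell's equation. If $\vp_1\ne0$, then $U_{\pm,0A'}=(3\Psi_2\pm2\beta\vp_1)(\kappa,\sigma)$. By \eqref{fact}, the conjugate of this spinor lies in $\ker A_\mp$. If $(\kappa,\sigma)\neq0$, one of the two kernels is therefore nontrivial, and Lemma \ref{ker} gives $\Psi_2=\pm2\beta\vp_1$. Then $(\bar\kappa,\bar\sigma)$ lies in both kernels, which is impossible.

Now use \eqref{tw}, with $\nu=1$ or $2$. Maxwell's equation gives $\cD f=3i\omega f$. The $(\nu-1,0)$ coefficient of $B=4\beta^2|\vp|^2$ gives $\cD z=4i\omega z-\omega^2h$. So \eqref{tw} becomes
$$128\big(\omega^2|h|^2+|z|^2\big)-48\omega\Im(z\bar h)+1584\omega^2|f|^2=0 .$$
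This forces $\omega=0$ and $z=0$.
\end{proof}

\begin{proposition}
The case $\nu=1$, that is $(\vp_1,\Psi_2)\ne0$, is impossible.
\end{proposition}
\begin{proof}
\emph{Step 1: a limit.} By Lemma \ref{kundt} the metric has Kundt's form \cite[Ch.~31]{Ste},
$$g=2\,du\,(dv+H\,du+W_idx^i)-h_{ij}(u,x)dx^idx^j .$$
Since $\Phi_{01}=\Psi_1=0$, the $W_i$ are affine in $v$. The function $\Re\Psi_2$ is a nonzero multiple of $H_{vv}$ plus terms built from $h$ and $W_v$, so $H$ is quadratic in $v$. Similarly $F_{vi}=0$, the components $F_{uv}$ and $F_{ij}$ do not depend on $v$, and $F_{ui}$ is affine in $v$.

Equations \eqref{12}--\eqref{4e} are then polynomial in $v$, so they hold for all $v$. The pull-backs of $(g,F)$ by $(u,v)\mapsto(u_0+\varepsilon u,v/\varepsilon)$ converge smoothly as $\varepsilon\to0$, and the limit satisfies the same equations. On $u=v=0$, the components of boost weight zero are unchanged and the others vanish.

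If $\vp_1\equiv0$, the limit has $F=0$ and $J\ne0$. This contradicts Proposition \ref{vac}. So we assume $\vp_1\ne0$, choose $\iota$ with $\vp_2=0$, and put $\zeta=\Psi_2/\vp_1$. We claim that, in the scale $|\vp_1|=1$,
\begin{equation}\label{claim}
Y_{11'}=Y_{20'}=Z_{11'}=Z_{20'}=0 .
\end{equation}
For this we use $Y_{10'}=Z_{10'}=0$ and
\begin{gather*}
Y_{11'}=\delta\vp_1=2\tau\vp_1,\qquad Y_{20'}=\bar\delta\vp_1,\\
Z_{11'}=\delta\Psi_2-3\tau\Psi_2,\qquad Z_{20'}=(\nabla_l\Psi)_3-\bar\delta\Psi_2 .
\end{gather*}

\emph{Step 2: $\zeta^2\neq4\beta^2$.} By \eqref{rows}, $A_\pm$ are injective and their images contain no cube. Also $K_{00'}=0$. Put $w_m=w_{01'}$ and suppose $w_m\ne0$.

By Lemma \ref{alt} there are two possibilities. Either $\cP=0$, or $\Psi\propto\vp^2$ and $\cN\propto|y|^4$. In the second case $\cP$ is invariant under boosts and spins of the frame, so it alters only the $(2,2)$ coefficient of \eqref{sig}.

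Take $k=0$ at the point. By \eqref{ZY}, $\tau=i\zeta w_m/2\beta$. In both cases we also have
$$(\nabla_l\Psi)_3=-\frac{3i\zeta}{2\beta}\Psi_2\bar w_m .$$
When $\Psi\propto\vp^2$, this is the identity $(\nabla_l\Psi)_3=\frac32\zeta Y_{20'}$. When $\cP=0$, the form $k$ is closed, and $w$ is a Killing field in the scale $k\equiv0$. Then $w_m\bar\delta\Psi_2+\bar w_m\delta\Psi_2=0$, and the formula follows from the values of $Z_{11'}$ and $Z_{20'}$ in \eqref{ZY}.

The coefficient of $y$ in $X_a$ has only an $n$-component, equal to $\frac i\beta\vp_1w_m(6\zeta^2-8)$. The coefficient of $y^3$ in $X_al^a$ is $-\frac i\beta\vp_1\bar w_m(6\zeta^2-8)$. To lowest order, $p=3\Psi_2(y\bar yw_m-y^2\bar w_m)$. The $(1,3)$ coefficient of \eqref{sig} therefore gives $|3\zeta^2-4|^2=96(|\zeta|^2-4)$, that is,
$$(3|\zeta|^2-20)^2+48(\Im\zeta)^2=0 .$$
This means $\zeta=\pm2\beta$, which is excluded. So $w_m=0$. Then \eqref{ZY} gives $\delta\log|\vp_1|^2=-4k_{01'}$, and \eqref{claim} follows.

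\emph{Step 3: $\zeta^2\equiv4\beta^2$.} We may take $\zeta=-2\beta$. We first show that $U_{+,20'}=0$. If $\Psi_3\equiv0$, then $(\nabla_l\Psi)_3=-3\beta Y_{20'}$, and this follows directly. If $\Psi_3\neq0$, then $A_\pm$ are injective by Lemma \ref{ker}. In that case $K_{00'}=0$, and \eqref{rows} gives $U_{+,20'}=\Psi_3K_{00'}=0$.

Hence $U_{-,20'}=-2\beta\bar\delta\vp_1$, while $U_{+,11'}=2\beta\delta\vp_1$. The $(1,2)$ coefficient of \eqref{fact} reads $\bp_1\delta\vp_1=\vp_1\delta\bp_1$. As $|\vp_1|=1$, both sides vanish, and \eqref{claim} follows.

\emph{Step 4: conclusion.} By \eqref{claim}, $\tau=0$. So $W_v=0$, and the limit is
$$2\,du\,dv+K_1(x)v^2du^2-h,$$
with $\vp_1$ constant. Let $K_2$ be the curvature of $h$. Then $\Psi_2$ is proportional to $K_1+K_2$, and the tangential components of the Cotton tensor on $u=v=0$ are proportional to $d(2K_2-K_1)$. By \eqref{claim}, both $K_1$ and $K_2$ are constant.

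The limit is thus a product with parallel field, and \eqref{prod} must vanish. For a real nonzero field this is impossible, because $504^2<4\cdot135\cdot880$.
\end{proof}

\begin{proposition}\label{null}
The case $\nu=2$, that is $\vp_1=\Psi_2=0$, is impossible. This remains true if the $(4,4)$ coefficients of \eqref{4o} and \eqref{4e} are not assumed to vanish.
\end{proposition}
\begin{proof}
We use the compacted spin coefficient formalism \cite[\S4.12]{PR}. Since $\eth'\tau=|\tau|^2+2\Lambda$ is real and $\tau$ is constant along $l$, a rescaling that is constant along $l$ makes $\tau=0$. Then $o$ is recurrent and $\Lambda=\Phi_{00}=\Phi_{01}=\Phi_{02}=0$. By Lemma \ref{kundt} and the Bianchi identities, $\chi=\Phi_{11}$ is constant on each wave front. The space of rays of a front is a surface of constant curvature $2\chi$.

Put $f=\vp_2$, $\psi=\Psi_3$, $s=Z_{21'}=\eth\psi$ and $t=Z_{30'}$. In this proof a prime on a function denotes $\eth'$. Equations \eqref{12} and the commutators give
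$$\eth f=0,\qquad\eth f'=2\chi f,\qquad\eth f''=6\chi f',\qquad\eth s=0,\qquad\eth t=2\chi\psi .$$
To lowest degree in $(y,\bar y)$,
\begin{gather*}
Y_{0'}=y^3f',\qquad Z_{0'}=y^3t,\qquad Z_{1'}=3y^2s,\qquad C=4y^3s',\\
DY_{0'}=y^4f''+2\chi fy^3\bar y,\qquad DZ_{0'}=y^4t'+2\chi\psi y^3\bar y,\qquad DZ_{1'}=y^3(4s'+2\chi\psi),\\
o^AD\Psi_A=y^4\psi'+y^3\bar ys,\qquad\iota^AD\Psi_A=y^3(4\psi'+t)+3y^2\bar ys .
\end{gather*}
The $(3,2)$ coefficients of \eqref{3e} and \eqref{3o} are
\begin{equation}\label{n1}
3t\bar\psi+3\bar s\psi+5f'\bar f=0,\qquad f'\bar\psi+t\bar f+3\bar sf=0 .
\end{equation}
The $(4,2)$ coefficient of \eqref{4e} is $345t\bar s+57t'\bar\psi-39\bar s\psi'-33f''\bar f=0$. Subtracting $19$ times $\eth'$ of the first equation in \eqref{n1}, we obtain
\begin{equation}\label{n2}
4f''\bar f=3\bar s(3t-\psi').
\end{equation}

\emph{Step 1: $s=0$.} Suppose $s\ne0$, and let $z$ be a stereographic coordinate on the surface with $\bar m\propto\partial_z$. Then $f$ represents a holomorphic one-form, and $f,s,\psi,t$ are real analytic. So we may treat $z$ and $\bar z$ as independent.

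Put $\zeta=\psi/f$ and $x=\bar\zeta$. Since $x'=\bar s/\bar f\neq0$ and $x''=0$, the function $x$ is an affine parameter on each line $\bar z={\rm const}$. It is thus a M\"obius function of $z$. Its pole moves with $\bar z$ if $\chi\neq0$, and is at infinity if $\chi=0$. Along such a line, \eqref{n1} and \eqref{n2} give
$$\psi=(x^2-\tfrac53)f_x+3xf,\qquad(3x^2-1)f_{xx}+24xf_x+36f=0 .$$
With $x_0=1/\sqrt3$, the one-form is therefore
$$\big(c_+(x-x_0)^{-3}+c_-(x+x_0)^{-3}\big)dx .$$
It is rational, does not depend on $\bar z$, and vanishes at $x=\infty$. Hence $\chi=0$.

If $c_+c_-\neq0$, the affine function $x$ takes the values $\pm x_0$ at two fixed points, so it does not depend on $\bar z$. Then $\zeta$ does not depend on $z$. This is false, because $\zeta=3x+(x^2-\frac53)f_x/f$ has poles at $\pm x_0$.

If only one coefficient is nonzero, the same formula gives $|\zeta|^2\mp x_0(\zeta-3\bar\zeta)=5$. Then $\zeta$ is real, hence constant, and $s=0$.

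\emph{Step 2: $\chi=t=f'=\psi'=0$.} By \eqref{n2}, $f''=0$. So $\chi f'=0$, and $\eth f'=2\chi f$ gives $\chi=0$. The $(3,3)$ coefficient of \eqref{4e} is now
$$128|\psi'|^2+128|t|^2+104\Re(t\bar\psi')+88|f'|^2=0,$$
which is a positive definite form.

\emph{Step 3: conclusion.} Normalize $f=1$ on a front. Put $h=Z_{31'}$, $j=Y_{31'}$, $\Pi=\Phi_{21}$ and $r=|\psi|^2$. Equations \eqref{12}, \eqref{div} and the Ricci identity give
$$\eth h=\tfrac{20}3+2\psi\bar\Pi,\qquad\eth j=2\bar\Pi,\qquad j'=2\psi .$$
By \eqref{3e} and \eqref{3o}, $5j-\bar\psi h$ is real and $3h-\bar\psi j$ is imaginary. Applying $\eth'$,
\begin{equation}\label{n3}
\bar\psi h'=\tfrac{50}3\psi+(2r-10)\Pi,\qquad3h'=2r-20+(2\psi-6\bar\psi)\Pi .
\end{equation}
To lowest degree we now have $DY_{0'}=DZ_{0'}=0$ and
$$DY_{1'}=y^3(yj'+\bar y\,\eth j),\qquad DZ_{1'}=y^3(yh'+\bar y\,\eth h),\qquad C=y^4h'.$$
The $(4,3)$ coefficient of \eqref{4o} is $10r+20+18\bar\psi\Pi=3h'-10\psi\Pi$. With \eqref{n3} it becomes
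$$(\psi+3\bar\psi)\Pi=-(r+5).$$
Eliminating $h'$ and $\Pi$ yields
$$3r^2-90r-75+(6r-15)\bar\psi^2-25\psi^2=0 .$$
The imaginary part shows that $\psi^2=\pm r$, and the real part leaves only $\psi^2=15$. Then $\Pi=-\psi/3$, $h'=10$ and $\eth h=-10/3$.

Finally, the $(4,3)$ coefficient of \eqref{4e} is
$$128h'\bar\psi-19\big(h'\bar\psi+\psi\,\overline{\eth h}\big)-76r\Pi-66(\psi+\Pi)+396\Pi-504\bar\psi=\tfrac{2560}3\psi\neq0 .$$
This is a contradiction.
\end{proof}

All cases with $\vp\neq0$ are excluded, so $F=0$. By Proposition \ref{vac} and (III), the Weyl tensor is of type N wherever it is nonzero. Result (N) completes the proof of Theorem \ref{T1} in rank one.

\section{Generalization to Yang--Mills fields}

Let $E$ have arbitrary rank, and suppose that $\vp\neq0$ on an open set. We reduce to the previous section.

Fix $\xi$ and put $N=\vp(\xi)$. The matrices $NN^*$ and $N^*N$ have the same largest eigenvalue $a$ and the same smallest eigenvalue $b$. By \eqref{12}, $3a+b=3b+a$. So $NN^*=\frac3{20}B$ is scalar. Polarizing in $\xi$, we see that $\vp_{AB}$ is a scalar spinor times a unitary matrix. On a smaller open set, $E$ is therefore an orthogonal sum of smooth bundles $E_j$, on which $\vp$ acts by distinct, mutually proportional, nonzero spinors $\vp^{(j)}$.

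Write $\nabla=\nabla^0+S$, where $S$ is the off-diagonal part. If $S\equiv0$, each $E_j$ is parallel and has scalar curvature. It is then locally a sum of line bundles, and the previous section gives a contradiction.

So assume $S\neq0$. The off-diagonal blocks of the Yang--Mills equation are
$$\big(\vp^{(j)}-\vp^{(k)}\big)_{AB}S_{jk}^{AA'}=0 .$$
Hence $\vp$ is null, say $\vp\propto y^2$, and $o_AS^{AA'}=0$. Since $S$ is skew-Hermitian, $S_a=l_aS'$.

The off-diagonal blocks of $Y_{A'}$ are now multiples of $y^3\bar o_{A'}$, not all zero. In $M_3$, the terms quadratic in the field contribute only multiples of $|y|^6$ to these blocks. The terms linear in the field have the same coefficients as in rank one. The $(3,k)$ coefficients with $k\le2$ therefore give $\bP^{A'}\bar o_{A'}\propto\bar y^3$, that is,
$$\Psi_0=\Psi_1=\Psi_2=0 .$$

Now consider the diagonal blocks. As $S\wedge S=0$, the connection $\nabla^0$ has the scalar curvature given by $\vp^{(j)}$ on $E_j$. Terms linear in $S$ are off-diagonal. Terms quadratic in $S$ occur only in $M_4$, through the monomials $|Y|^2$, $\bp DY$, $\bP^{A'}DY_{A'}$ and their conjugates. Each of these terms is a multiple of $|y|^8$. The same holds for $\bar E$.

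So $(g,\vp^{(j)})$ satisfies \eqref{12}--\eqref{4e}, except possibly for the $(4,4)$ coefficients. It is aligned, with $\nu=2$. Lemma \ref{kundt} does not use those coefficients, and Proposition \ref{null} gives a contradiction.

Thus $F=0$. The equation is then locally a sum of untwisted Dirac equations, and Theorem \ref{T1} follows from the rank one case. \qed

\bigskip
\noindent\textbf{Concluding remarks}
\begin{enumerate}
\item The vanishing of $F$ uses only the first four moments, and it does not depend on (N) or (III). A nonzero gauge field is therefore always detected, on every open set where it is present, by the Taylor expansion of the tail to third order.
\item Both chiralities are used to separate the terms that are even and odd in $F$. The classification for a single charged Weyl equation is not addressed here.
\item Theorem \ref{T1} gives $F=0$ everywhere. It does not describe the metric near boundary points of the zero set of the Weyl tensor.
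\end{enumerate}

\end{document}
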